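\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}
\title[Finite size corrections for rational approximation of $|x|$]{Finite size corrections and an exact evaluation for the best rational approximation of $|x|$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Stahl proved that the error of the best uniform approximation to $|x|$ on $[-1,1]$ by rational functions of degree $n$ is asymptotic to $8e^{-\pi\sqrt n}$. Varga, Ruttan and Carpenter conjectured that for even $n$ this is the first term of an expansion in powers of $n^{-1/2}$. We prove the conjecture, and show that the shift $n\mapsto n+3/4$ removes every term after the first, leaving an exponentially small relative error. This follows from an exact evaluation: for each even $n$ the error equals $G_{4n+3}^{-12}$, where $G_D$ is Ramanujan's class invariant. More generally, we determine the least absolute error for $\sqrt t$ on $[a^2,1]$, $0\le a<1$, in terms of a modular equation, and we express the best approximant by quadratures. The proof uses a contour integral identity in which the degree enters only as a linear coefficient.
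\end{abstract}
\maketitle

\section{Introduction}\label{S1}

Minimax errors can seldom be computed exactly, and so are usually studied as the degree tends to infinity. The standard example for rational functions is the approximation of $|x|$. Say that a real rational function has type $(\mu,\nu)$ if its numerator and denominator have degrees at most $\mu$ and $\nu$, and write
$$
E_{\mu,\nu}=\min_{r\ {\rm of\ type}\ (\mu,\nu)}\ \max_{-1\le x\le 1}\big|\,r(x)-|x|\,\big| .
$$
The polynomial error $E_{n,0}$ is of order $1/n$ \cite{Be14}. Newman \cite{Ne64} discovered that $E_{n,n}$ decays exponentially in $\sqrt n$, and Vyacheslavov \cite{Vy75} showed that its exact order is $e^{-\pi\sqrt n}$. From high precision computations, Varga, Ruttan and Carpenter \cite{VRC91} conjectured that
\begin{equation}\label{1.1}
\lim_{n\to\infty}e^{\pi\sqrt n}E_{n,n}=8 .
\end{equation}
This was proved by Stahl \cite{St92}, who later extended it to $x^\alpha$ on $[0,1]$ \cite{St03}.

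The convergence in (\ref{1.1}) is slow: at $n=40$ the product is only about $6.65$. The value $8$ was found by Richardson extrapolation, and the success of that procedure led to a second conjecture in \cite{VRC91}. It asserts that there is a complete asymptotic expansion
\begin{equation}\label{1.2}
e^{\pi\sqrt n}E_{n,n}\sim 8+\frac{c_1}{n^{1/2}}+\frac{c_2}{n}+\frac{c_3}{n^{3/2}}+\cdots,\qquad n\to\infty,\quad n\ {\rm even}.
\end{equation}
(For odd $n$ one has $E_{n,n}=E_{n-1,n-1}$.) To our knowledge (\ref{1.2}) has remained unproved, and (\ref{1.1}) is the sharpest result in the literature.

The idea of shifting $n$ is suggested by work on finite size corrections in random matrix theory. Forrester and Trinh \cite{FT19}, extending an observation of Bornemann \cite{Bo16}, considered the smallest eigenvalue in the Laguerre $\beta$ ensemble. They began with an exact contour integral in which the matrix size is merely a parameter. Integration by parts then showed that the first correction is a multiple of the derivative of the limit law. A shift of the matrix size therefore cancels this correction and improves the rate of convergence. See \cite{Bo24,FRS26} for later developments.

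We likewise look for the optimal shift in (\ref{1.2}). It can be read off from an exact contour integral identity with $n$ as a parameter. With $\phi(n)=8e^{-\pi\sqrt n}$, the first correction turns out to be $\frac34\phi'(n)$. Here the shift cancels not only this term but all the later ones as well, so that
\begin{equation}\label{1.3}
E_{n,n}=8e^{-\pi\sqrt{n+3/4}}\Big(1+O\big(e^{-2\pi\sqrt n}\big)\Big),\qquad n\ {\rm even}.
\end{equation}
This proves (\ref{1.2}) and gives every $c_j$ in closed form. Moreover, the identity can be solved exactly. We show that for every $n\ge0$
\begin{equation}\label{1.4}
E_{n+1,n}=8q^{1/2}\prod_{j=1}^\infty\big(1+q^{2j-1}\big)^{-12},\qquad q=e^{-\pi\sqrt{4n+3}},
\end{equation}
and $E_{n,n}=E_{n+1,n}$ when $n$ is even. In Ramanujan's notation \cite{Ra14}, the right hand side of (\ref{1.4}) is $G_{4n+3}^{-12}$. The proof does not use (\ref{1.1}), and so gives a new proof of Stahl's theorem for $|x|$.

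The classical exact solution closest to (\ref{1.4}) is due to Zolotarev \cite{Zo77,Ak90}. It minimises the \emph{relative} error for $\sqrt t$ on $[a^2,1]$, and degenerates as $a\to0$. Our argument treats the \emph{absolute} error for all $0\le a<1$, and (\ref{1.4}) is the case $a=0$. The conversion of equioscillation into a boundary value problem for a phase function is an old idea, used in this setting in \cite{St92,St03} and for polynomials in \cite{EY07}. The particular feature of our phase is that it is an elliptic integral whose modulus varies with $x$.

Section \ref{S2} describes the extremal function, and the contour integral identity is derived in Section \ref{S3}. In Section \ref{S4} we evaluate its two sides, obtaining the result for general $a$ (Theorem \ref{T1}), the formula (\ref{1.4}) (Theorem \ref{T2}), and the expansion (\ref{1.2}) (Corollary \ref{C1}). Section \ref{S5} gives some special values.

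\section{The extremal function}\label{S2}
\subsection{Background theory}
For $0\le a<1$ and an integer $n\ge0$, let
\begin{equation}\label{2.1}
\mathcal E_n(a)=\min_{P,Q}\ \max_{a^2\le t\le1}\Big|\frac{P(t)}{Q(t)}-\sqrt t\,\Big|,\qquad \deg P\le\lceil n/2\rceil,\quad \deg Q\le\lfloor n/2\rfloor .
\end{equation}
We use the Chebyshev alternation theorem in the following form \cite[Ch.~II]{Ac56}. A continuous real function on a compact interval has a unique best approximant of type $(\mu,\nu)$. Suppose that this is $P/Q\ne0$ in lowest terms, and put $d=\min(\mu-\deg P,\nu-\deg Q)$. Then the error attains its maximum modulus, with alternating signs, at $\mu+\nu+2-d$ points or more.

By uniqueness, a best approximant to $|x|$ on $[-1,1]$ is even, and so is a rational function of $t=x^2$. Hence
\begin{equation}\label{2.2}
E_{n+1,n}=\mathcal E_n(0),\qquad E_{n,n}=\mathcal E_{2\lfloor n/2\rfloor}(0).
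\end{equation}

We write the complete elliptic integral as a function of the parameter $m$, the square of the modulus:
$$
K(m)=\int_0^{\pi/2}\frac{d\vartheta}{\sqrt{1-m\sin^2\vartheta}},\qquad m\in\mathbb C\setminus[1,\infty).
$$
The following properties are classical \cite{BB87,WW27}. The functions
\begin{equation}\label{2.3}
u(s)=K(1-s)=s^{-1/2}K(1-1/s),\qquad v(s)=s^{-1/2}K(1/s)
\end{equation}
are analytic off $(-\infty,0]$ and $(-\infty,1]$ respectively. They form a basis of solutions of
\begin{equation}\label{2.4}
s(s-1)y''+(2s-1)y'+\tfrac14y=0 .
\end{equation}
As $m\to0$ off the negative axis, $K(1-m)/K(m)=\pi^{-1}\log(16/m)+O(m)$. Finally, for $b,c>0$ the symmetric function
$$
I(b,c)=\int_0^{\pi/2}\frac{d\vartheta}{\sqrt{b^2\cos^2\vartheta+c^2\sin^2\vartheta}}=\frac1bK\Big(1-\frac{c^2}{b^2}\Big)
$$
satisfies Gauss' identity
\begin{equation}\label{2.5}
I(b,c)=I\big(\tfrac12(b+c),\sqrt{bc}\,\big).
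\end{equation}

\subsection{Location of the extreme values}
Fix $n$ and $a$, and put $E=\mathcal E_n(a)$. Comparison with a constant shows that $0<E\le(1-a)/2$, and that the minimiser in (\ref{2.1}) is nonzero. Write it as $P/Q$ in lowest terms, and set
$$
r(x)=\frac{P(x^2)}{Q(x^2)},\qquad e(x)=r(x)-x .
$$
The next lemma is a count of zeros. Its consequence is that $e$ takes no value in $[-E,E]$ anywhere in the complex plane, except on $[a,1]$.

\begin{lemma}\label{L1}
The functions $r$ and $e$ have the following properties.
\begin{itemize}
\item[(i)] There are points $a=x_0<x_1<\dots<x_{n+1}=1$ with $e(x_j)=(-1)^jE$. These are the only complex zeros of $e^2-E^2$. The zeros $x_0$ and $x_{n+1}$ are simple and the others are double.
\item[(ii)] For $x\in\mathbb C$, one has $e(x)\in[-E,E]$ if and only if $x\in[a,1]$. On $(x_j,x_{j+1})$ the derivative $e'$ is nonzero, with sign $(-1)^{j+1}$.
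\item[(iii)] The function $r$ has no poles in $\Re x>0$, and is finite and positive on $[0,\infty)$. Also $r(x)+x>E$ for $x>0$, and $x_1>E$. If $a>0$ then $r(0)>E$.
\end{itemize}
\end{lemma}

\begin{proof}
Write $e(x)=H(x)/Q(x^2)$, where $H(x)=P(x^2)-xQ(x^2)$. The polynomial $H$ is nonzero and has degree at most $n+1-2d$. By alternation it has at least $n+1-d$ zeros in $(a,1)$. Hence $d=0$, and $H$ is a constant multiple of $\prod_{j=0}^n(\xi_j-x)$ with $a<\xi_0<\dots<\xi_n<1$. Separating $H$ into even and odd parts gives Newman's form \cite{Ne64},
$$
r(x)=x\,\frac{1+w(x)}{1-w(x)},\qquad w(x)=\prod_{j=0}^n\frac{\xi_j-x}{\xi_j+x}.
$$
For $\Re x>0$ we have $|w(x)|<1$, so $r$ has no poles there and is positive on $(0,\infty)$. Also $r(0)=1/\sum_j\xi_j^{-1}>0$, so $e>0$ on $[0,\xi_0)$.

For each real $c$, the polynomial $H(x)-cQ(x^2)$ is nonzero and has degree at most $n+1$. Thus $e^2-E^2$ has at most $2n+2$ zeros, counted with multiplicity. The $n+2$ alternation points are zeros, and those interior to $[a,1]$ are at least double. This forces both endpoints to be alternation points, fixes the multiplicities, and leaves no other zeros. Since $e(a)>0$, we obtain (i).

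If $|c|<E$, then $e-c$ has a zero in each of the $n+1$ intervals $(x_j,x_{j+1})$. So these zeros are simple and there are no others, which gives (ii).

For $x>0$ the number $r(x)+x=e(-x)$ is positive, and by (ii) it lies outside $[-E,E]$. The same is true of $r(0)=e(0)$ when $a>0$. Finally, $x_1-E=r(x_1)>0$.
\end{proof}

\section{A contour integral identity}\label{S3}
\subsection{An elliptic integral associated with $r$}
Introduce the quartic in $\rho$
\begin{align*}
D(x,\rho)&=\big((\rho-x)^2-E^2\big)\big((\rho+x)^2-E^2\big)\\
&=\big(\rho^2-(x+E)^2\big)\big(\rho^2-(x-E)^2\big),
\end{align*}
together with the complete integrals
$$
\omega_1(x)=\int_{x+E}^\infty\frac{d\rho}{\sqrt{D(x,\rho)}}\quad(x>0),\qquad
\omega_2(x)=\int_0^\pi\frac{d\vartheta}{2\sqrt{x^2+E^2+2Ex\cos\vartheta}}\quad(x>E).
$$
The substitution $\rho=(x+E)/\sin\vartheta$ gives $\omega_1=I(x+E,2\sqrt{xE})$, and halving the angle gives $\omega_2=I(x+E,x-E)$. By (\ref{2.5}) these equal $\frac12I(x,E)$ and $I(x,\sqrt{x^2-E^2})$ respectively. Thus
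\begin{equation}\label{3.1}
\omega_1(x)=\frac1{2E}\,u\Big(\frac{x^2}{E^2}\Big),\qquad \omega_2(x)=\frac1E\,v\Big(\frac{x^2}{E^2}\Big).
\end{equation}

Let $\mathcal Q$ be the open quadrant $\Re x>0$, $\Im x>0$. If $\Im x>0$, or if $x>E$, the segments $S_\pm=\pm x+[-E,E]$ are disjoint. Their complement in the Riemann sphere is then doubly connected. On this complement $\sqrt D$ has a single valued branch with $\sqrt D\sim\rho^2$ at infinity, and the form $d\rho/\sqrt D$ is holomorphic, including at $\rho=\infty$. Denote by $\Pi(x)$ its integral around a simple loop which separates $S_+$ from $S_-$.

For $x\in\mathcal Q$, Lemma \ref{L1}(ii) applied to $x$ and $-x$ shows that $r(x)\notin S_+\cup S_-$. We may therefore form
\begin{equation}\label{3.2}
\int_{r(x)}^\infty\frac{d\rho}{\sqrt{D(x,\rho)}}
\end{equation}
along any path avoiding the two segments. Different paths change the value by integer multiples of $\Pi(x)$. Both (\ref{3.2}) and $\Pi$ are locally analytic in $x$, since a path that avoids the segments still does so for nearby $x$. Hence any germ of (\ref{3.2}) continues along every path in $\mathcal Q$. By the monodromy theorem it defines an analytic function on $\mathcal Q$, which we call a branch of (\ref{3.2}).

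\begin{lemma}\label{L2}
Every branch of (\ref{3.2}) extends analytically across the positive imaginary axis and is real there. It is $O(1/|x|)$ as $x\to\infty$ in $\mathcal Q$.
\end{lemma}

\begin{proof}
Let $x=iy$ with $y>0$. The extended real $\rho$ axis separates $S_+$ from $S_-$, and contains $r(x)$. For real $\rho$ we have $D=|(\rho-x)^2-E^2|^2>0$. Integrating along this axis shows that $\Pi(x)$ and one value of (\ref{3.2}) are real, so all values are real. They are analytic in $x$ near $iy$. This includes the poles of $r$, because the form is regular at $\rho=\infty$.

For large $x$ put $\rho=x\zeta$. The form becomes
$$
\frac1x\,\frac{d\zeta}{\sqrt{\big((\zeta-1)^2-E^2/x^2\big)\big((\zeta+1)^2-E^2/x^2\big)}},
$$
and the segments shrink to $\zeta=\pm1$. The lower limit $r(x)/x$ is an odd rational function, so it tends to $0$ or to $\infty$. In the first case, integrate straight to $\zeta=0$ and then along the imaginary axis. In the second, integrate radially to $\infty$. Either way we obtain a value of (\ref{3.2}) which is analytic for large $x$ and is $O(1/|x|)$. Integration along the whole imaginary $\zeta$ axis gives $\Pi(x)=O(1/|x|)$. A given branch differs from the value just constructed by a fixed multiple of $\Pi$, and the estimate follows.
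\end{proof}

\subsection{Values on the real axis}
For $x>0$ put $c(x)=(r^2-x^2-E^2)/(2Ex)$, so that
$$
1-c=\frac{(E-e)(r+x+E)}{2Ex},\qquad 1+c=\frac{(E+e)(r+x-E)}{2Ex}.
$$
By Lemma \ref{L1}(iii) the factors $r+x\pm E$ are positive. Hence on $x>0$ the functions $1\mp c$ have the same signs as $E\mp e$, and the same zeros with the same multiplicities. It follows that there is a unique continuous function $\theta$ on $(a,1]$ with
\begin{equation}\label{3.3}
r(x)^2=x^2+E^2+2Ex\cos\theta(x),\qquad j\pi<\theta(x)<(j+1)\pi\ \ {\rm on}\ (x_j,x_{j+1}).
\end{equation}
This function is analytic on $(a,1)$. Indeed, near an interior point $x_j$, $\sin\frac12(\theta-j\pi)$ is the square root of $\frac12(1-(-1)^jc)$ that changes sign at $x_j$, and this is analytic because the zero is double. Define
\begin{equation}\label{3.4}
\Theta(x)=\int_0^{\theta(x)}\frac{d\vartheta}{2\sqrt{x^2+E^2+2Ex\cos\vartheta}},\qquad a<x\le1 .
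\end{equation}
The radicand is at least $r(x)^2$ when $x<x_1$, and at least $(x-E)^2>0$ when $x\ge x_1$. So $\Theta$ is also analytic on $(a,1)$.

\begin{proposition}\label{P1}
There is a branch $J$ of (\ref{3.2}) which extends continuously to the positive real axis, with
\begin{equation}\label{3.5}
\begin{aligned}
\Im J(x)&=0, && 0<x<a,\\
J(x)&=\omega_1(x)+i\Theta(x), && a<x<1,\\
\Im J(x)&=(n+1)\,\omega_2(x), && x>1 .
\end{aligned}
\end{equation}
Moreover $J(x)=O(\log(1/|x|))$ as $x\to0$ in $\mathcal Q$.
\end{proposition}

\begin{proof}
Consider first real $x$ slightly less than $x_1$. Then $x>E$, $0<\theta(x)<\pi$ and $e'(x)<0$. So as we approach $x$ from $\mathcal Q$, the point $r$ approaches $S_+$ from below. On the lower side of $S_+$ we have $\sqrt D=-i\sqrt{|D|}$. Integrating along this side to $x+E$, and then to $+\infty$, gives a branch $J$ with boundary value
$$
\omega_1(x)+i\int_{r(x)}^{x+E}\frac{d\rho}{\sqrt{|D(x,\rho)|}}=\omega_1(x)+i\Theta(x).
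$$
For the equality put $\rho^2=x^2+E^2+2Ex\cos\vartheta$, so that $|D|=4E^2x^2\sin^2\vartheta$. By the identity theorem, $J$ now agrees near the whole positive axis with the analytic continuation of $\omega_1+i\Theta$, taken above the points $a$ and $1$. It remains to compute this continuation.

The function $1-c^2$ has a simple zero at $x=1$. Hence $\theta-(n+1)\pi$ is an odd analytic function of $\sqrt{1-x}$ near $x=1$. Since $|c|>1$ for $x>1$, it continues along $(1,\infty)$ with purely imaginary values. Split (\ref{3.4}) at $\vartheta=(n+1)\pi$. The first part equals $(n+1)\omega_2(x)$. The second is an integral over a vertical segment, on which the radicand lies between $(x+(-1)^{n+1}E)^2$ and $r(x)^2$. The radicand is therefore positive, and this part is purely imaginary. This gives the third line of (\ref{3.5}), and continuity at $x=1$.

Suppose that $a>0$. In the same way, $\theta$ is an odd analytic function of $\sqrt{x-a}$ near $a$, and is purely imaginary on $(0,a)$. There $r(x)>x+E$, and the same substitution gives
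$$
J(x)=\omega_1(x)\pm\int_{x+E}^{r(x)}\frac{d\rho}{\sqrt{D(x,\rho)}}
$$
with a fixed sign. This is real. It equals either $T$ or $2\omega_1-T$, where $T(x)$ denotes (\ref{3.2}) taken along the horizontal ray to $+\infty$. Because $r(0)>E$, the function $T$ is analytic at $x=0$. By (\ref{3.1}), $\omega_1$ is analytic in $\mathcal Q$ and is $O(\log(1/|x|))$ at the origin. The bound on $J$ follows.

If $a=0$, then $r$ is even with $r(0)=E$, so $c$ is analytic at $0$ and $c(0)=0$. Thus $\theta$ and $\Theta$ are analytic at $0$. The formula $J=\omega_1+i\Theta$ then holds for all small $x\in\mathcal Q$, and gives the same bound.
\end{proof}

\subsection{The identity}
On each part of the boundary of $\mathcal Q$, one of $\Re J$ and $\Im J$ is now known without reference to $r$. Multiplying by a suitable square root makes the known part imaginary throughout. Let $\sigma(t)=\sqrt{(t-a^2)(t-1)}$ in the upper half plane, with $\sigma(t)\sim t$ at infinity. Its boundary values are $-|\sigma|$ for $t<a^2$, $i|\sigma|$ for $a^2<t<1$, and $|\sigma|$ for $t>1$.

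\begin{proposition}\label{P2}
The error $E=\mathcal E_n(a)$ satisfies
\begin{equation}\label{3.6}
\int_{a^2}^1\frac{\omega_1(\sqrt t)}{|\sigma(t)|}\,dt=(n+1)\int_1^\infty\frac{\omega_2(\sqrt t)}{|\sigma(t)|}\,dt ,
\end{equation}
and no other $E\in(0,1)$ satisfies this equation. For $a<x<1$ the best approximant is
\begin{equation}\label{3.7}
r(x)=(x+E)\,\operatorname{dn}\Big((x+E)\,\Theta(x)\ \Big|\ \frac{4xE}{(x+E)^2}\Big),
\end{equation}
where $\operatorname{dn}(\,\cdot\,|m)$ is the Jacobi elliptic function with parameter $m$, and
\begin{equation}\label{3.8}
\Theta(x)=\frac{|\sigma(x^2)|}{\pi}\bigg((n+1)\int_1^\infty\frac{\omega_2(\sqrt t)\,dt}{(t-x^2)|\sigma(t)|}-{\rm p.v.}\!\int_{a^2}^1\frac{\omega_1(\sqrt t)\,dt}{(t-x^2)|\sigma(t)|}\bigg).
\end{equation}
\end{proposition}

\begin{proof}
The function $F(t)=J(\sqrt t)/\sigma(t)$ is analytic in the upper half plane, and is $O(|t|^{-3/2})$ at infinity. It is continuous up to the real axis, except at $0$, $a^2$ and $1$. At these points it grows at most like an inverse square root times a logarithm. By Lemma \ref{L2} and Proposition \ref{P1},
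$$
\Im F(t)=\begin{cases}0,& t<a^2,\\ -\omega_1(\sqrt t)/|\sigma(t)|,& a^2<t<1,\\ (n+1)\,\omega_2(\sqrt t)/|\sigma(t)|,& t>1 .\end{cases}
$$
Cauchy's theorem gives $\int_{\mathbb R}F(t)\,dt=0$, and the imaginary part of this is (\ref{3.6}). The function $\omega_1=\frac12I(x,E)$ is strictly decreasing in $E$, while $\omega_2=K(E^2/x^2)/x$ is strictly increasing. So the solution is unique.

The same bounds justify Cauchy's formula $F(z)=\pi^{-1}\int_{\mathbb R}\Im F(t)\,(t-z)^{-1}dt$ for $\Im z>0$. Let $z\to x^2\in(a^2,1)$, where $\Re F=\Theta/|\sigma|$. This gives (\ref{3.8}). Finally, with $m=4xE/(x+E)^2$, equations (\ref{3.3}) and (\ref{3.4}) read
$$
r=(x+E)\sqrt{1-m\sin^2(\theta/2)},\qquad (x+E)\Theta=\int_0^{\theta/2}\frac{d\vartheta}{\sqrt{1-m\sin^2\vartheta}},
$$
and together these are (\ref{3.7}).
\end{proof}

\section{Functional form of the error}\label{S4}
\subsection{Two product formulas}
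Both sides of (\ref{3.6}) factorise. This is a case of the product formulas for Legendre functions of the first kind \cite[Ch.~15]{WW27} and second kind \cite{Du75}, at degree $-1/2$. We need them for complex arguments, so we include a proof.

\begin{lemma}\label{L3}
Let $A>1$ and $0\le B<A$, and put
$$
s_{1,2}=\tfrac12\Big(1+AB\pm\sqrt{(A^2-1)(B^2-1)}\Big).
$$
Then
\begin{align}
\int_{B^2}^{A^2}\frac{u(s)\,ds}{\sqrt{(A^2-s)(s-B^2)}}&=2\,u(s_1)u(s_2),\label{4.1}\\
\int_{A^2}^{\infty}\frac{v(s)\,ds}{\sqrt{(s-A^2)(s-B^2)}}&=v(s_1)v(s_2).\label{4.2}
\end{align}
\end{lemma}

\begin{proof}
Suppose first that $B>1$. Write $A=\cosh(\alpha+\beta)$ and $B=\cosh(\alpha-\beta)$ with $\alpha,\beta>0$, so that $\{s_1,s_2\}=\{\cosh^2\alpha,\cosh^2\beta\}$. Substitute
$$
2s-1=\cosh2\alpha\cosh2\beta+\sinh2\alpha\sinh2\beta\cdot\begin{cases}\cos\varphi&{\rm in}\ (\ref{4.1}),\\ \cosh\varphi&{\rm in}\ (\ref{4.2}).\end{cases}
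$$
The left hand sides become $U=\int_0^\pi u(s)\,d\varphi$ and $V=\int_0^\infty v(s)\,d\varphi$. We regard these as symmetric functions of $\alpha,\beta>0$. If $y$ solves (\ref{2.4}) and $\varrho=2\alpha$, the chain rule gives
$$
\Big(\partial_\varrho^2+\coth\varrho\,\partial_\varrho+\frac14\Big)y(s)=\mp\frac{\partial_\varphi^2\,y(s)}{\sinh^2\varrho},
$$
with the upper sign for $\cos\varphi$ and the lower sign for $\cosh\varphi$. The integral over $\varphi$ of the right hand side vanishes. Indeed, $\partial_\varphi s=0$ at the finite endpoints, and in the second case $v(s)$ and its derivatives in $\varphi$ and $\varrho$ are $O(e^{-\varphi/2})$. The operator on the left is that of (\ref{2.4}) in the variable $\cosh^2\alpha$. So $U$ and $V$ are linear combinations of $u(\cosh^2\alpha)$ and $v(\cosh^2\alpha)$, with coefficients depending on $\beta$.

As $\alpha\to0$ we have $U\to\pi u(\cosh^2\beta)$, while $u(1)=\pi/2$ and $v$ is unbounded. This proves (\ref{4.1}).

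As $\alpha\to\infty$ we have $v(\cosh^2\alpha)\sim\pi e^{-\alpha}$, while $u(\cosh^2\alpha)$ is of order $\alpha e^{-\alpha}$. Since $s\ge\sinh2\alpha\sinh2\beta\cosh^2(\varphi/2)$, we also have $V=O(e^{-\alpha})$. So $V$ is a multiple of $v(\cosh^2\alpha)$, and by symmetry $V=Cv(s_1)v(s_2)$ for a constant $C$. When $\alpha$ and $\beta$ both tend to infinity,
$$
V\sim\pi e^{-\alpha-\beta}\int_0^\infty\frac{d\varphi}{\cosh(\varphi/2)}=\pi^2e^{-\alpha-\beta}.
$$
Hence $C=1$, which proves (\ref{4.2}).

Now fix $A$ and let $B$ vary in $[0,A)$. For $B\ge1$ the numbers $s_1,s_2$ are real and exceed $1$. For $B<1$ they are nonreal complex conjugates. They therefore remain in the domains of $u$ and $v$. The right hand sides of (\ref{4.1}) and (\ref{4.2}) are symmetric in $s_1,s_2$, and so are analytic in $B$, including at $B=1$. To treat the left hand sides, write $2s=A^2+B^2+(A^2-B^2)\cos\varphi$, or the same with $\cosh\varphi$. This shows that they are analytic on $(0,A)$. They are continuous at $B=0$ by dominated convergence, because $u$ has only a logarithmic singularity at $0$. The identities therefore hold for all $B\in[0,A)$.
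\end{proof}

\subsection{General $a$}
Insert (\ref{3.1}) in (\ref{3.6}), put $t=E^2s$, and apply Lemma \ref{L3} with $A=1/E$ and $B=a/E$. The result is
$$
u(s_1)u(s_2)=(n+1)\,v(s_1)v(s_2).
$$
Here $s_1s_2=\frac14(A+B)^2$ and $(s_1-1)(s_2-1)=\frac14(A-B)^2$. Setting $m_j=1/s_j$ and using (\ref{2.3}), we obtain the error for every interval and every degree.

\begin{theorem}\label{T1}
Let $0\le a<1$ and $n\ge0$. For $E\in(0,1)$ define the unordered pair $m_1,m_2$ by
\begin{equation}\label{4.3}
m_1m_2=\Big(\frac{2E}{1+a}\Big)^2,\qquad (1-m_1)(1-m_2)=\Big(\frac{1-a}{1+a}\Big)^2 .
\end{equation}
These numbers lie in $(0,1)$ if $E\le a$, and are nonreal complex conjugates if $E>a$. Then $\mathcal E_n(a)$ is the unique $E\in(0,1)$ for which
\begin{equation}\label{4.4}
\frac{K(1-m_1)}{K(m_1)}\cdot\frac{K(1-m_2)}{K(m_2)}=n+1 .
\end{equation}
\end{theorem}

\begin{remark}\label{R1}
In the real case put $m_1=k^2$ and $m_2=1-l^2$, and let $k'$, $l'$ be the complementary moduli. Then (\ref{4.4}) is the classical modular equation of degree $n+1$ between $k$ and $l$, and (\ref{4.3}) becomes
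$$
a=\frac{1-k'l}{1+k'l},\qquad \mathcal E_n(a)=\frac{kl'}{1+k'l}.
$$
For $n=0$ we have $k=l$, which gives $\mathcal E_0(a)=(1-a)/2$. For $n=1$ we have $k=(1-l')/(1+l')$, which gives $\mathcal E_1(a)=(1-a)^2/(8(1+a))$. These are the elementary values for approximation by a constant and by a linear function of $t$.
\end{remark}

\subsection{The case $a=0$}
When $a=0$, the numbers $1-m_1$ and $1-m_2$ are nonreal conjugates with product $1$. They therefore equal $e^{\pm4i\psi}$ for some $0<\psi<\pi/4$, and the first equation in (\ref{4.3}) gives $E=\sin2\psi$. Write
$$
k=\sin\psi,\qquad k'=\cos\psi,\qquad \mathsf K=K(k^2),\qquad \mathsf K'=K(k'^2).
$$

\begin{lemma}\label{L4}
For $0<\psi<\pi/4$,
$$
K(1-e^{4i\psi})=e^{-i\psi}\,\mathsf K,\qquad K(e^{4i\psi})=\tfrac12e^{-i\psi}\big(\mathsf K'+i\mathsf K\big).
$$
\end{lemma}

\begin{proof}
For $\psi=iy$ with $y$ real, (\ref{2.5}) gives $I(1,e^{-2y})=e^yI(\cosh y,1)$. This is the first identity for imaginary $\psi$. Both of its sides are analytic in the strip $|\Re\psi|<\pi/4$, so it holds throughout the strip.

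For the second identity, start from $K(m)=\int_0^1((1-s^2)(1-ms^2))^{-1/2}ds$ and put $z=e^{i\psi}s$. Then
$$
K(e^{4i\psi})=e^{-i\psi}\int_0^{e^{i\psi}}\frac{dz}{\sqrt{1-2z^2\cos2\psi+z^4}} .
$$
The integrand is analytic in the unit disk. Deform the path to the segment $[0,1]$, followed by the arc from $1$ to $e^{i\psi}$. On the segment, the substitution $z=\tan(\vartheta/2)$ gives $\mathsf K'/2$. On the arc, $z=e^{i\vartheta}$ gives
$$
\frac i2\int_0^\psi\frac{d\vartheta}{\sqrt{\sin^2\psi-\sin^2\vartheta}}=\frac i2\,\mathsf K .\qedhere
$$
\end{proof}

The two factors in (\ref{4.4}) are complex conjugates, so by Lemma \ref{L4} that equation reads
\begin{equation}\label{4.5}
\frac14\Big(\frac{\mathsf K'}{\mathsf K}\Big)^2+\frac14=n+1 .
\end{equation}
This is the origin of the shift $n\mapsto n+3/4$. Now recall Jacobi's product formula \cite[Ch.~3]{BB87},
$$
2kk'=8q^{1/2}\prod_{j=1}^\infty(1+q^{2j-1})^{-12},\qquad q=e^{-\pi\mathsf K'/\mathsf K}.
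$$
Combining it with (\ref{4.5}), $E=2kk'$ and (\ref{2.2}) gives the exact evaluation.

\begin{theorem}\label{T2}
Let $n\ge0$. Let $k\in(0,1)$ be the singular modulus determined by $K(1-k^2)/K(k^2)=\sqrt{4n+3}$, and put $q=e^{-\pi\sqrt{4n+3}}$. Then
\begin{equation}\label{4.6}
E_{n+1,n}=\mathcal E_n(0)=2k\sqrt{1-k^2}=8q^{1/2}\prod_{j=1}^\infty\big(1+q^{2j-1}\big)^{-12}.
\end{equation}
If $n$ is even, this is also the value of $E_{n,n}$ and of $E_{n+1,n+1}$.
\end{theorem}

\subsection{The optimal shift}
The conjectured expansion, with explicit bounds, follows from the product in (\ref{4.6}).

\begin{corollary}\label{C1}
For every even $n\ge0$,
\begin{equation}\label{4.7}
1-13e^{-2\pi\sqrt{n+3/4}}<\frac{E_{n,n}}{8e^{-\pi\sqrt{n+3/4}}}<1 .
\end{equation}
The sequence $e^{\pi\sqrt n}E_{n,n}$, $n=0,2,4,\dots$, increases strictly to $8$. The expansion (\ref{1.2}) holds, and its coefficients are generated by
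\begin{equation}\label{4.8}
8+\sum_{j\ge1}c_jy^j=8\exp\Big(-\pi\,\frac{\sqrt{1+3y^2/4}-1}{y}\Big),\qquad |y|<\frac2{\sqrt3}.
\end{equation}
In particular,
$$
c_1=-3\pi,\qquad c_2=\frac{9\pi^2}{16},\qquad c_3=-\frac{9\pi(\pi^2-8)}{128}.
$$
\end{corollary}

\begin{proof}
Since $q\le e^{-\pi\sqrt3}<0.005$, the product in (\ref{4.6}) lies between $\exp(-12q/(1-q^2))>1-13q$ and $1$. This is (\ref{4.7}). The product increases with $n$, and so does the remaining factor $8\exp(\pi\sqrt n-\pi\sqrt{n+3/4})$ of $e^{\pi\sqrt n}E_{n,n}$. This factor is the right hand side of (\ref{4.8}) at $y=n^{-1/2}$. The product differs from $1$ by less than any power of $1/n$, and (\ref{1.2}) follows.
\end{proof}

Any shift other than $3/4$ leaves a relative error of exact order $n^{-1/2}$. With the shift $3/4$, the relative error is asymptotic to $-12q$, so the order of the remainder in (\ref{1.3}) cannot be improved.

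\begin{remark}
For fixed $a>0$ the corresponding variable is $n+1$. Indeed $E=\mathcal E_n(a)\le\mathcal E_n(0)$ tends to zero faster than any power of $1/n$, and (\ref{4.3}) gives $m_1=a^{-1}E^2(1+O(E^2))$ and $m_2=4a/(1+a)^2+O(E^2)$. By (\ref{2.5}), $K(m_2)/K(1-m_2)=2K(a^2)/K(1-a^2)+O(E^2)$. Thus (\ref{4.4}) implies
$$
\mathcal E_n(a)=4\sqrt a\,\exp\Big(-\pi(n+1)\frac{K(a^2)}{K(1-a^2)}\Big)\big(1+O(nE^2)\big).
$$
\end{remark}

\section{Special values and numerics}\label{S5}
The right hand side of (\ref{4.6}) is $G_{4n+3}^{-12}=8f^{-12}$, where $f=\mathfrak f(\sqrt{-4n-3})$ is Weber's class invariant. Exact errors can therefore be read from the classical tables \cite{We08,Ra14}. The values of $G_3$, $G_7$, $G_{15}$ and $G_{27}$ give
$$
E_{0,0}=\frac12,\qquad E_{2,1}=\frac18,\qquad E_{4,3}=\frac{7-3\sqrt5}{16},\qquad E_{6,6}=\frac{(2^{1/3}-1)^4}{2}.
$$
The first two are the familiar errors of the approximants $1/2$ and $x^2+1/8$. Table \ref{Ta1} lists four cases in which $f$ is the real root of a cubic. It also compares the exact error with the shifted and unshifted approximations. To the accuracy shown, the exact values agree with those obtained by the Remez algorithm in \cite{VRC91}.

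\begin{table}[ht]
\small
\begin{tabular}{r|r|l|l|l|l}
$n$&$4n+3$&equation for $f$&$E_{n,n}=8f^{-12}$&$8e^{-\pi\sqrt{n+3/4}}$&$8e^{-\pi\sqrt n}$\\ \hline
2&11&$f^3=2f^2-2f+2$&$4.3689\times10^{-2}$&$4.3705\times10^{-2}$&$9.4096\times10^{-2}$\\
4&19&$f^3=2f+2$&$8.5015\times10^{-3}$&$8.5016\times10^{-3}$&$1.4940\times10^{-2}$\\
10&43&$f^3=2f^2+2$&$2.6896\times10^{-4}$&$2.6896\times10^{-4}$&$3.8775\times10^{-4}$\\
40&163&$f^3=6f^2-4f+2$&$1.5613\times10^{-8}$&$1.5613\times10^{-8}$&$1.8794\times10^{-8}$
\end{tabular}
\caption{Exact minimax errors for $|x|$, and the effect of the shift.}\label{Ta1}
\end{table}

\section{Concluding remarks}
We have shown that the corrections to Stahl's limit (\ref{1.1}), to every order in $n^{-1/2}$, come from the single shift $n\mapsto n+3/4$. The shift arises from the identity (\ref{3.6}), which also determines the minimax error at each finite degree.

The appearance of singular moduli has a geometric interpretation, which was not needed in the proofs. The quartic $D(x,\rho)$ depends on $x$ only through $t=x^2$. By Lemma \ref{L1}(i), $D(x,r(x))$ is a constant times $(t-a^2)(t-1)$ times the square of a rational function of $t$. The best approximant therefore gives a section of the elliptic surface $Y^2=(t-a^2)(t-1)D(\sqrt t,\rho)$, and $J$ is the abelian integral of this section, as in the work of Manin \cite{Ma63}. Equation (\ref{3.6}) is a relation between periods forced by the existence of the section. This parallels the link between extra algebraic curves on K3 surfaces and complex multiplication, due to Shioda and Inose \cite{SI77}.

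Our argument relies on two special features of the square root. The error is a rational function of $x$, so that its extreme values can be counted, and it has only two branches as a function of $t$. Neither holds for $t^\alpha$ with general $\alpha$, and the corrections to Stahl's formula in \cite{St03} for $\alpha\ne1/2$ are not determined here. It would be interesting to know the optimal shift in that case, and how many terms it removes.

\end{document}
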